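\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,latexsym,theorem,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newenvironment{proof}{\noindent\textbf{Proof\ }}{\hspace*{\fill}$\Box$\medskip}
\newenvironment{proof*}[1]{\noindent\textbf{#1\ }}{\hspace*{\fill}$\Box$\medskip}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
{\theorembodyfont{\rmfamily}\newtheorem{remark}{Remark}}

\begin{document}

\title{Heat smoothing on the Hamming cube with values in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We disprove the heat smoothing conjecture of Mendel and Naor for $K$--convex spaces. It fails in a quotient of $\ell^p$ for every $p\neq2$, where we find the exact decay rate, and it fails in the UMD lattice $L^2+L^p$. For $p>2$ the same quotient also violates the dimension--free lower Riesz inequality on the cube.
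\end{abstract}

\section{Introduction}

Let $X$ be a complex Banach space and let $\Omega_n=\{-1,1\}^n$ carry the uniform probability $\mathbb P$. A function $f:\Omega_n\to X$ has a Walsh expansion
\[ f(x)=\sum_{A\subset\{1,\dots,n\}}\hat f(A)\,x_A,\qquad x_A=\prod_{j\in A}x_j, \]
and we write $\|f\|_q$ for its norm in $L^q(\Omega_n,X)$. Let $D_jf(x)=\frac12(f(x)-f(x^{(j)}))$, where $x^{(j)}$ is $x$ with the $j$--th sign flipped. The Laplacian $\Delta=\sum_jD_j$ multiplies $\hat f(A)$ by $|A|$. For $w\in\C$ the operator $w^\Delta$ multiplies it by $w^{|A|}$, and $P_t=e^{-t\Delta}$ is the heat semigroup.

The function $f$ lies in the \emph{$k$--th tail space} if $\hat f(A)=0$ whenever $|A|<k$. Put
\[ H_q(X;k,t)=\sup\frac{\|P_tf\|_q}{\|f\|_q},\qquad \gap_q(X;k)=\inf\frac{\|\Delta f\|_q}{\|f\|_q}, \]
where $n$ is arbitrary and $f\ne0$ runs over the $k$--th tail space. For scalars and $q=2$ these numbers are $e^{-kt}$ and $k$. In general, the formula $f=\int_0^\infty P_t\Delta f\,\dd t$ gives
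\begin{equation}\label{eq:gapH}
\gap_q(X;k)\geqslant\Big(\int_0^\infty H_q(X;k,t)\,\dd t\Big)^{-1}.
\end{equation}

In their construction of super--expanders, \textsc{Mendel} and \textsc{Naor} \cite[Theorem 5.1]{MN} proved that
\[ H_q(X;k,t)\leqslant Ce^{-ck\min(t,t^B)} \]
if $X$ is $K$--convex (equivalently, of nontrivial type) and $1<q<\infty$. The constants $c,C,B$ depend on $X$ and $q$. Their \emph{heat smoothing conjecture} \cite[Remark 5.5]{MN} says that one can take $B=1$:
\begin{equation}\label{eq:conj}
H_q(X;k,t)\leqslant Ce^{-ckt}\qquad\text{for all }k\geqslant1,\ t>0.
\end{equation}
By \eqref{eq:gapH} this would make the gap linear in $k$. We show that both statements are false. For $1<p<\infty$ let
\[ \theta=\arccos\Big|1-\frac2p\Big|,\qquad \alpha=\frac{\pi}{2\theta},\qquad \omega(t)=2\artanh\Big(\tanh^\alpha\frac t2\Big). \]
Then $\alpha>1$ unless $p=2$, and $\omega(t)\sim2^{1-\alpha}t^\alpha$ as $t\to0$.

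\begin{theorem}\label{T:main}
Let $1<p<\infty$, $p\neq2$. There is a quotient $X_p$ of $\ell^p$ such that, for all $1\leqslant q\leqslant\infty$, $k\geqslant1$, $t>0$ and $0<\eta\leqslant1$,
\begin{equation}\label{eq:main}
H_q(X_p;k,t)\geqslant\frac\eta8\tan\frac\theta2\;e^{-k\,\omega((1+\eta)t)},\qquad \gap_q(X_p;k)\leqslant C_p\,k^{1/\alpha}.
\end{equation}
In particular \eqref{eq:conj} fails in $X_p$ for every $q$. Both estimates are sharp for $q=p$:
\[ \lim_{k\to\infty}\frac1k\log H_p(X_p;k,t)=-\omega(t),\qquad \gap_p(X_p;k)\geqslant c_p\,k^{1/\alpha}. \]
\end{theorem}

A quotient of $\ell^p$ is uniformly convex and UMD, hence $K$--convex. Since $\alpha\to\infty$ as $p\to1$ or $p\to\infty$, no exponent $B$ works for all UMD spaces. The conjecture also fails in a classical function space.

\begin{theorem}\label{T:lattice}
Let $1<p<\infty$, $p\ne2$, and let $X$ be the UMD lattice $L^2(0,\infty)+L^p(0,\infty)$. For all $1\leqslant q\leqslant\infty$ and $k\geqslant2$,
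\[ \gap_q(X;k)\leqslant C_p\,\frac{k}{(\log k)^2}. \]
\end{theorem}

Earlier work was in the positive direction. \textsc{Heilman}, \textsc{Mossel} and \textsc{Oleszkiewicz} \cite{HMO} proved the scalar conjecture for $k=1$ and for functions with values in $\{-1,0,1\}$. The closest work is that of \textsc{Eskenazis} and \textsc{Ivanisvili} \cite{EI}. They bounded $H_q$ by a conformal map of a domain on which $w^\Delta$ is bounded, and they verified the conjecture for functions with narrow spectrum. The upper bound $e^{-k\omega(t)}$ behind the last line of Theorem \ref{T:main} is theirs; our contribution is that it is attained. We know of no earlier counterexample in a $K$--convex space. The case $X=\C$ is not decided here.

\paragraph{Stochastic representation of the heat semigroup}
Let $W$ be a real Brownian motion. For $a\in\C$ the process $aW$ moves in the plane, and it drives the martingale
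\[ \mathcal M^a_s=1+\int_0^s\mathcal M_u^a\,a\,\dd W_u=e^{aW_s-a^2s/2}. \]
Write $\mathcal M^a=\mathcal M^a_1$. The Gaussian analogue of $w^\Delta$ sends $\mathcal M^a$ to $\mathcal M^{wa}$. It thus rotates and dilates the increments of the driving process. Moreover $\E\mathcal M^{wa}\mathcal M^b=e^{wab}$, so that testing the semigroup on these martingales produces entire functions of $z=ab$.

\paragraph{Strategy and motivation}
Our argument resembles the scheme by which \textsc{Domelevo} and \textsc{Petermichl} \cite{DP} bounded the Hilbert transform by its dyadic model. They build from sign tosses a planar walk whose increments are rotated by the dyadic operator. They then show that the $L^p$ norms of the martingales driven by the walk tend to their Brownian values, which bounds the discrete operator from below. For the operator $w^\Delta$ our scheme reads
\[ \begin{array}{ccc}
M^a&\overset{w^\Delta}{\longrightarrow}&M^{wa}\\
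\downarrow&&\downarrow\\
\mathcal M^a&\longrightarrow&\mathcal M^{wa}
\end{array} \]
where $M^a$ is a discrete martingale and the vertical arrows mean convergence of norms. Our walks need neither the memory nor the stopping times of \cite{DP}.

The new difficulty is that $M^a$ has Walsh coefficients of every degree, so it is not in a tail space. We therefore run finitely many rotated walks side by side and divide out the span of their joint coefficients of low degree. A linear combination of test martingales survives in the quotient if its first $k$ moments in $z$ vanish. This turns the conjecture into a problem of weighted polynomial approximation in the plane, which can be solved.

\begin{remark}
Several other ingredients are classical. The passage from the cube to Gaussian exponentials is used in complex hypercontractivity \cite{Bec,Wei,Epp}. That estimates in subspaces and quotients of $L^p$ are linked to extension and factorization problems goes back to \textsc{Kwapie\'n} \cite{Kwa}. Lemma \ref{L:plane} uses P\'olya's representation of the Borel transform \cite{Boas}. Lemma \ref{L:corner} is an instance of a phenomenon from weighted potential theory \cite{ST}: a corner of the external field can repel the equilibrium measure.
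\end{remark}

\section{Random walks, quotients and scalings}

\paragraph{Construction of the discrete random walks}
On $\Omega_n$ put $\delta=1/n$, $\dd B_l=\sqrt\delta\,x_l$ and $B_l=\dd B_1+\dots+\dd B_l$. For $a\in\C$, the planar walk $aB$ drives the martingale
\[ M^a_l=1+\sum_{m=1}^lM^a_{m-1}\,a\,\dd B_m=\prod_{m=1}^l(1+a\,\dd B_m). \]
We write $M^a=M^a_n$.

\begin{lemma}\label{L:rotation}
For $a,b,w\in\C$ we have
\[ \widehat{M^a}(A)=(a\sqrt\delta)^{|A|},\qquad w^\Delta M^a=M^{wa},\qquad \E M^aM^b=(1+ab/n)^n. \]
\end{lemma}

\begin{proof}
Expanding the product gives the first two identities. The third follows from the independence of the signs.
\end{proof}

\paragraph{Construction of the quotient}
Call $f:\Omega_n\to X$ \emph{flat} if $\|m(\Delta)f(x)\|_X$ is independent of $x$ for every function $m$. For such $f$, the ratios that define $H_q$ and $\gap_q$ do not depend on $q$. Let $p'=p/(p-1)$.

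\begin{lemma}\label{L:quotient}
Let $a_i,b_i\in\C$ and $\lambda_i\in\C\setminus\{0\}$ be finitely many numbers, and put $z_i=a_ib_i$. Assume that $\sum_i\lambda_iz_i^j=0$ for $0\leqslant j<k$. For each $n$ there are a quotient $Z$ of some $\ell^p_d$ and a flat function $f:\Omega_n\to Z$ in the $k$--th tail space with $\|f\|_p\leqslant1$ and
\[ \|w^\Delta f\|_p\geqslant\frac{\big|\sum_i\lambda_i(1+wz_i/n)^n\big|}{\sum_i|\lambda_i|\,\|M^{a_i}\|_p\|M^{b_i}\|_{p'}},\qquad w\in\C. \]
\end{lemma}

\begin{proof}
Let $\nu_i=|\lambda_i|\|M^{a_i}\|_p\|M^{b_i}\|_{p'}$ and $S=\sum_i\nu_i$. Let $E$ be the $L^p$ space of functions of the pair $(i,y)$, where $i$ has probability $\nu_i/S$ and $y$ is uniform in $\Omega_n$. It is isometric to some $\ell_d^p$. We pair it bilinearly with the corresponding space $E^*=L^{p'}$. With $xy$ the coordinatewise product, define $F:\Omega_n\to E$ and $G:\Omega_n\to E^*$ by
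\[ F(x)(i,y)=\frac{M^{a_i}(xy)}{\|M^{a_i}\|_p},\qquad G(x)(i,y)=\frac{\lambda_i}{|\lambda_i|}\frac{M^{b_i}(xy)}{\|M^{b_i}\|_{p'}}. \]
All their values are unit vectors. Let
\[ Y=\operatorname{span}\{\hat F(A):|A|<k\},\qquad Z=E/Y, \]
and let $f$ be the image of $F$ in $Z$. Then $f$ lies in the $k$--th tail space and $\|f\|_p\leqslant1$.

The translations $\tau_xh(i,y)=h(i,xy)$ are isometries of $E$. Each $\hat F(A)$ is an eigenvector of all of them, so they act isometrically on $Z$. Since $m(\Delta)f(x)=\tau_x\big(m(\Delta)f(1,\dots,1)\big)$, the function $f$ is flat.

Lemma \ref{L:rotation} gives
\[ \langle\hat F(A),G(x)\rangle=\frac{x_A\,\delta^{|A|}}S\sum_i\lambda_iz_i^{|A|}, \]
which vanishes for $|A|<k$. So $G(x)$ is a functional of norm one on $Z$. By the same lemma,
\[ \langle w^\Delta F(x),G(x)\rangle=\frac1S\sum_i\lambda_i\,\E M^{wa_i}M^{b_i}=\frac1S\sum_i\lambda_i(1+wz_i/n)^n. \]
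The lower bound follows.
\end{proof}

\paragraph{Notations}
Put $\kappa=\cos\theta=|1-2/p|$ and $r_0=\tan(\theta/2)$. The lens
\[ \mathcal L=\Big\{w:\Big|\arg\frac{1-w}{1+w}\Big|<\theta\Big\} \]
is the intersection of the two discs with centres $\pm i\cot\theta$ and radius $1/\sin\theta$. It has corners at $\pm1$ and contains the disc $|w|<r_0$. Its support function $N(z)=\sup_{w\in\mathcal L}\Rea(zw)$ is
\begin{equation}\label{eq:N}
N(z)=\begin{cases}|\Rea z|&\text{if }|\Ima z|\leqslant\kappa|z|,\\ (|z|-\kappa|\Ima z|)/\sin\theta&\text{otherwise.}\end{cases}
\end{equation}
The function
\[ \varphi(w)=\frac{1-\zeta^\alpha}{1+\zeta^\alpha},\qquad\zeta=\frac{1-w}{1+w}, \]
maps $\mathcal L$ conformally onto the unit disc and is continuous on $\overline{\mathcal L}$. It satisfies $\varphi(0)=0$ and $\varphi(e^{-t})=e^{-\omega(t)}$.

We write $\gamma$ for the standard Gaussian measure on $\R$ and $L\psi=x\psi'-\psi''$. The letters $c,C$ denote positive constants that depend only on $p$.

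\paragraph{Convergence result}
For $0<r<1$ define
\[ D(k,r)=\sup\frac{\big|\sum_i\lambda_ie^{rz_i}\big|}{\sum_i|\lambda_i|e^{N(z_i)}}, \]
the supremum being over the nonzero finitely supported measures $\sum_i\lambda_i\delta_{z_i}$ on $\C$ with $\sum_i\lambda_iz_i^j=0$ for $0\leqslant j<k$. As $r\in\mathcal L$, we have $D(k,r)\leqslant1$.

\begin{theorem}[Passage to the Brownian limit]\label{T:limit}
For every $0\leqslant D'<D(k,r)$ there are an integer $n$, a quotient $Z$ of some $\ell_d^p$, and a flat function $f:\Omega_n\to Z$ in the $k$--th tail space such that $\|r^\Delta f\|_p>D'\|f\|_p$.
\end{theorem}

Section \ref{S:moments} compares the discrete and the continuous martingales. Section \ref{S:aux} contains two estimates on polynomials, one for each counterexample. Theorems \ref{T:main}, \ref{T:lattice} and \ref{T:limit} are proved in Section \ref{S:proofs}. Section \ref{S:riesz} applies the spaces $X_p$ to Riesz transforms.

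\section{Consistency and moment estimates}\label{S:moments}

\begin{lemma}[Discrete moments]\label{L:discrete}
For $a\in\C$ and $1<p<\infty$,
\[ \lim_{n\to\infty}\|M^a\|_p=\|\mathcal M^a\|_p=\exp\Big(\frac{(p-1)(\Rea a)^2+(\Ima a)^2}2\Big). \]
For $\psi\in C_c^\infty(\R)$ we have $\Delta[\psi(B_n)]=(L\psi)(B_n)+O(n^{-1/2})$, uniformly on $\Omega_n$.
\end{lemma}

\begin{lemma}[Continuous moments]\label{L:continuous}
Every $z\in\C$ can be written as $z=ab$ with $\|\mathcal M^a\|_p\|\mathcal M^b\|_{p'}=e^{N(z)}$.
\end{lemma}

\begin{proof*}{Proof of Lemma \ref{L:discrete}}
For small $u\in\C$,
\[ |1+u|^p=1+p\Rea u+\frac p2\big((p-1)(\Rea u)^2+(\Ima u)^2\big)+O(|u|^3). \]
Insert $u=a\,\dd B_1$ and take expectations, which removes the linear term. Since $\E|M^a|^p=(\E|1+a\,\dd B_1|^p)^n$, we obtain the stated limit. The value of $\|\mathcal M^a\|_p$ follows from $\E e^{sW_1}=e^{s^2/2}$.

Next, Taylor's formula gives
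\[ D_j[\psi(B_n)]=\tfrac12\big(\psi(B_n)-\psi(B_n-2\,\dd B_j)\big)=\psi'(B_n)\,\dd B_j-\psi''(B_n)\,\delta+O(\delta^{3/2}). \]
It remains to sum over $j$.
\end{proof*}

\begin{proof*}{Proof of Lemma \ref{L:continuous}}
For $z=0$ take $a=b=0$. Otherwise let $\phi=\arg z$, and choose
\[ 2\arg a=\phi+\chi,\qquad2\arg b=\phi-\chi, \]
with $\chi\in\R$ to be fixed. Put $\kappa_0=1-2/p$, so that $1-2/p'=-\kappa_0$. By Lemma \ref{L:discrete},
\[ \log\big(\|\mathcal M^a\|_p\|\mathcal M^b\|_{p'}\big)=\frac p4|a|^2\big(1+\kappa_0\cos(\phi+\chi)\big)+\frac{p'}4|b|^2\big(1-\kappa_0\cos(\phi-\chi)\big). \]
Choose $|a|$ and $|b|$, with product $|z|$, so that the two terms are equal. Since $pp'\sin^2\theta=4$, their sum is $|z|\sqrt\Pi/\sin\theta$, where
\[ \Pi=\big(1+\kappa_0\cos(\phi+\chi)\big)\big(1-\kappa_0\cos(\phi-\chi)\big)=(v-\sin\phi)^2+\sin^2\theta\cos^2\phi \]
and $v=\kappa_0\sin\chi$. The number $v$ can be chosen freely in $[-\kappa,\kappa]$.

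If $|\sin\phi|\leqslant\kappa$, take $v=\sin\phi$; then $\Pi=\sin^2\theta\cos^2\phi$. Otherwise take $v=\kappa\operatorname{sign}(\sin\phi)$; then $\Pi=(1-\kappa|\sin\phi|)^2$. In both cases we recover \eqref{eq:N}.
\end{proof*}

\section{Auxiliary approximation results}\label{S:aux}

The first lemma bounds the continuous quantity in Theorem \ref{T:limit}.

\begin{lemma}\label{L:plane}
For $k\geqslant1$, $t>0$ and $0<\eta\leqslant1$,
\[ D(k,e^{-t})\geqslant\frac{\eta\,r_0}8\,e^{-k\,\omega((1+\eta)t)}. \]
\end{lemma}

The second one serves for Theorem \ref{T:lattice}. Let $u_1<u_2$ be the two numbers $2$ and $p'$, and put $\beta=1/u_1-1/u_2>0$. For large $k$ set
\[ R=\frac{144\pi}\beta\frac{\sqrt k}{\log k},\qquad V(x)=\frac{x^2-R^2}2,\qquad\dd\nu=Re^{-V}\dd x. \]
Thus $\nu=\mu\gamma$ with $\mu=\sqrt{2\pi}\,Re^{R^2/2}$. Let
\[ \|g\|_*=\max\big(\|g\|_{L^{u_1}(\nu)},\|g\|_{L^{u_2}(\nu)}\big). \]

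\begin{lemma}\label{L:corner}
As $k\to\infty$,
\[ \sup\Big\{\Big|\int_{-1}^1Q(R+\xi/R)\,\dd\xi\Big|:\ \deg Q<k,\ \|Q\|_*\leqslant1\Big\}\longrightarrow0. \]
\end{lemma}

\begin{proof*}{Proof of Lemma \ref{L:plane}}
Write $r=e^{-t}$ and $D=D(k,r)$. Give the finitely supported measures on $\C$ the norm $\sum|\lambda_i|e^{N(z_i)}$. Then $D$ is the norm of the functional $\sum\lambda_ie^{rz_i}$ on the subspace where the first $k$ moments vanish.

Extend this functional with the same norm by the Hahn--Banach theorem. The extension is given by a function $\mathcal E$ on $\C$ with $|\mathcal E|\leqslant De^N$. The difference $e^{rz}-\mathcal E(z)$ annihilates the subspace, so it is a linear combination of the $k$ moment functionals. Hence
\[ \mathcal E(z)=e^{rz}-\sum_{j<k}q_j\frac{z^j}{j!} \]
for some $q_j\in\C$. Consider its Borel transform
\[ \mathcal B(w)=\frac1{w-r}-\sum_{j<k}\frac{q_j}{w^{j+1}}. \]
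Let $w\notin\overline{\mathcal L}$. By convexity there is $u$ with $|u|=1$ and $\Rea(uw)-N(u)=\dist(w,\mathcal L)$. Since $0,r\in\mathcal L$, we can integrate term by term and get
\[ \mathcal B(w)=u\int_0^\infty\mathcal E(\sigma u)e^{-\sigma uw}\,\dd\sigma. \]
Therefore
\begin{equation}\label{eq:borel}
|\mathcal B(w)|\leqslant\frac D{\dist(w,\mathcal L)}.
\end{equation}

Now put $s=1-r$, $\rho=1+\eta s$, and
\[ \Phi(w)=\varphi(w/\rho)^k\Big(\frac s{\rho+s-w}\Big)^2. \]
This function is holomorphic in $\rho\mathcal L$, continuous on the closure, and has a zero of order $k$ at the origin. The only pole of $\Phi\mathcal B$ in $\rho\mathcal L$ is thus at $r$, and
\begin{equation}\label{eq:residue}
\Phi(r)=\frac1{2\pi i}\int_{\partial(\rho\mathcal L)}\Phi(w)\mathcal B(w)\,\dd w.
\end{equation}

We estimate the right side. As $\mathcal L$ is convex and contains the disc $|w|<r_0$, the contour is at distance at least $\eta sr_0$ from $\mathcal L$. On the contour $\Rea w\leqslant\rho$, so $|\Phi(w)|\leqslant s^2/(s^2+|\rho-w|^2)$. The contour consists of two circular arcs, each shorter than a half circle. If $\sigma$ is arc length measured from the corner $\rho$, then $|\rho-w|\geqslant2\sigma/\pi$. Hence
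\[ \int_{\partial(\rho\mathcal L)}|\Phi|\,|\dd w|\leqslant2\int_0^\infty\frac{s^2\,\dd\sigma}{s^2+(2\sigma/\pi)^2}=\frac{\pi^2s}2. \]
With \eqref{eq:borel} and \eqref{eq:residue} this gives $\Phi(r)\leqslant\pi D/(4\eta r_0)$.

On the other hand $\rho+s-r=(2+\eta)s\leqslant3s$ and $\rho\leqslant1+\eta t\leqslant e^{\eta t}$. Since $\varphi$ increases on $(0,1)$,
\[ \Phi(r)\geqslant\frac19\,\varphi\big(e^{-(1+\eta)t}\big)^k=\frac19\,e^{-k\,\omega((1+\eta)t)}. \]
The lemma follows because $4/(9\pi)>1/8$.
\end{proof*}

\begin{proof*}{Proof of Lemma \ref{L:corner}}
Let $T=\sqrt k$. Take $k$ so large that $R\geqslant k^{1/3}$ and $R+1\leqslant T/2$. Let $Q\neq0$ be as in the lemma. Fix
\[ z=x_1+iy=R+\zeta/R,\qquad|\zeta|=1,\qquad\eta=\Ima\zeta>0, \]
so that $y=\eta/R$. Let
\[ \dd P(x)=\frac{y\,\dd x}{\pi|x-z|^2} \]
be the exit law from the upper half--plane of planar Brownian motion started at $z$. For each $a\in\C$ we have $\log|z-a|\leqslant\int\log|x-a|\,\dd P$, and so
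\[ \log|Q(z)|\leqslant\int_\R\log|Q|\,\dd P. \]
Put $V_-=\max(-V,0)$ and $U=V/u_2-\beta V_-$. Thus $U=V/u_1$ on $|x|<R$, and $U=V/u_2$ elsewhere. On $[-T,T]$ we write
\[ \log|Q|=\log(|Q|e^{-U})+V/u_2-\beta V_-. \]
We estimate these three terms and then the range $|x|>T$.

\emph{The first term.} We have $\dd P\leqslant R\,\dd x/(\pi\eta)$. Use H\"older's inequality with exponent $u_1$ on $|x|<R$ and with exponent $u_2$ elsewhere. This gives $\int|Q|e^{-U}\dd P\leqslant2\eta^{-1/u_1}$. By Jensen's inequality,
\[ \int_{-T}^T\log(|Q|e^{-U})\,\dd P\leqslant\int_\R\log(1+|Q|e^{-U})\,\dd P\leqslant\log\big(3\eta^{-1/u_1}\big). \]

\emph{The second term.} Expand $V(x)=V(x_1)+x_1(x-x_1)+(x-x_1)^2/2$. Here $V(x_1)\leqslant2$. The linear term has nonpositive integral over $[-T,T]$ because $x_1\geqslant0$. Therefore
\[ \int_{-T}^TV\,\dd P\leqslant2+\frac{yT}\pi. \]

\emph{The third term.} For $x=R-h$ with $1/R\leqslant h\leqslant R$, we have $V_-(x)\geqslant Rh/2$ and $|x-z|\leqslant2h$. Therefore
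\[ \int_{-T}^TV_-\,\dd P\geqslant\int_{1/R}^R\frac{Rh}2\,\frac y{4\pi h^2}\,\dd h=\frac\eta{4\pi}\log R. \]

\emph{The range $|x|>T$.} Since $\mu\geqslant1$, we have $\|Q\|_{L^2(\gamma)}\leqslant1$. Let $h_j$ be the orthonormal Hermite polynomials. Mehler's formula
\[ \sum_jv^jh_j(x)^2=(1-v^2)^{-1/2}e^{vx^2/(1+v)}, \]
with $v=k/(2x^2)\leqslant1/2$, yields
\[ |Q(x)|^2\leqslant\sum_{j<k}h_j(x)^2\leqslant2\,(2x^2/k)^ke^{k/2}. \]
So $\log|Q(x)|\leqslant k\big(1+\log(|x|/T)\big)$. As $|x-z|\geqslant|x|/2$ in this range,
\[ \int_{|x|>T}\log|Q|\,\dd P\leqslant\frac{16}\pi\,yT. \]

Adding the four estimates and using the definition of $R$, we find
\begin{align*}
\log|Q(z)|&\leqslant\log\big(3e^2\eta^{-1/u_1}\big)+\eta\Big(\frac{6T}R-\frac\beta{4\pi}\log R\Big)\\
&\leqslant\log\big(3e^2\eta^{-1/u_1}\big)-\frac{\beta\eta}{24\pi}\log k.
\end{align*}
By Cauchy's theorem the segment $[-1,1]$ in the lemma can be replaced by the upper half circle. The integral is therefore at most
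\[ 3e^2\int_0^\pi(\sin\phi)^{-1/u_1}\,k^{-\beta\sin\phi/(24\pi)}\,\dd\phi \]
in modulus. This tends to zero by dominated convergence, since $u_1>1$.
\end{proof*}

\section{Proofs of the main results}\label{S:proofs}

\begin{proof*}{Proof of Theorem \ref{T:limit}}
Choose an admissible measure $\sum\lambda_i\delta_{z_i}$ whose ratio exceeds $D'$. Factor each $z_i=a_ib_i$ by Lemma \ref{L:continuous}, and apply Lemma \ref{L:quotient} with $w=r$. As $n\to\infty$, the numerator in that lemma tends to $|\sum\lambda_ie^{rz_i}|$. By Lemma \ref{L:discrete}, the denominator tends to $\sum|\lambda_i|e^{N(z_i)}$. Any sufficiently large $n$ will do.
\end{proof*}

\begin{proof*}{Proof of Theorem \ref{T:main}}
Choose a sequence $(Z_m)$ of quotients of the spaces $\ell^p_d$, $d\geqslant1$, that is dense among all such quotients for the Banach--Mazur distance. Put
\[ X_p=\Big(\bigoplus_mZ_m\Big)_{\ell^p}. \]
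This is a quotient of $\ell^p$. Every quotient $Z$ of an $\ell^p_d$ embeds in it with distortion arbitrarily close to one. Hence $H_q(X_p;k,t)\geqslant H_q(Z;k,t)$ and $\gap_q(X_p;k)\leqslant\gap_q(Z;k)$.

The functions of Theorem \ref{T:limit} are flat, so $H_q(X_p;k,t)\geqslant D(k,e^{-t})$ for every $q$. Lemma \ref{L:plane} now gives the first inequality in \eqref{eq:main}. As $\artanh(x)/x$ increases and is at least $1$, we have $\artanh(x^\alpha)\leqslant(\artanh x)^\alpha$, that is, $\omega(2t)\leqslant2t^\alpha$. Taking $\eta=1$ we obtain
\begin{equation}\label{eq:simple}
H_q(X_p;k,t)\geqslant D(k,e^{-t})\geqslant\frac{r_0}8\,e^{-2kt^\alpha}.
\end{equation}
Suppose that \eqref{eq:conj} held with some $c>0$. Fix $t$ with $2t^\alpha<ct$ and let $k\to\infty$. This contradicts \eqref{eq:simple}, so the conjecture is false.

For the remaining assertions we use the complex hypercontractivity theorem of \textsc{Weissler} \cite{Wei}, completed by \textsc{Ivanisvili} and \textsc{Nazarov} \cite{IN}: \emph{if $1<p<\infty$ and $w\in\overline{\mathcal L}$, then $w^\Delta$ is a contraction on $L^p(\Omega_n,\C)$ for every $n$.} By Fubini's theorem it is a contraction on $L^p(\Omega_n,\ell^p)$. By lifting, the same holds with values in any quotient of $\ell^p$.

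Let $r=e^{-t}$. By convexity, the disc with centre $r$ and radius $(1-r)r_0$ lies in $\overline{\mathcal L}$. Cauchy's estimate for the derivative of $w\mapsto w^\Delta f$ gives
\[ \|\Delta P_tf\|_p\leqslant\frac r{(1-r)r_0}\|f\|_p\leqslant\frac{\|f\|_p}{r_0t}. \]
Take $t=k^{-1/\alpha}$. By \eqref{eq:simple} and Theorem \ref{T:limit} there is a flat $f$ in the $k$--th tail space with $\|P_tf\|_p>\frac{r_0}{16e^2}\|f\|_p$. Then $g=P_tf$ is flat, lies in the same tail space, and satisfies $\|\Delta g\|_p\leqslant Ck^{1/\alpha}\|g\|_p$. This proves the second inequality in \eqref{eq:main} for every $q$.

For sharpness we recall the argument of \cite{EI}. If $f$ lies in the $k$--th tail space, then $w^\Delta f/\varphi(w)^k$ is holomorphic in $\mathcal L$. The maximum principle gives
\[ H_p(X_p;k,t)\leqslant\varphi(e^{-t})^k=e^{-k\omega(t)}. \]
Letting $k\to\infty$ and then $\eta\to0$ in \eqref{eq:main} shows that $\frac1k\log H_p$ tends to $-\omega(t)$. Finally $\omega(t)\geqslant c\min(t,t^\alpha)$, so \eqref{eq:gapH} yields $\gap_p(X_p;k)\geqslant c\,k^{1/\alpha}$.
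\end{proof*}

\begin{proof*}{Proof of Theorem \ref{T:lattice}}
Write $\Gamma=\gap_q(X;k)$. Since $\Gamma\leqslant k$, we may assume that $k$ is large, and we may also assume $\Gamma>0$. We use the notation of Lemma \ref{L:corner}.

Identify the scalar functions on $(\Omega_n,\mu\mathbb P)$ with step functions on $(0,\mu)$. Conditional expectations are contractions on $L^2$ and on $L^p$. So the norm induced by $X$ is that of $L^2(\mu\mathbb P)+L^p(\mu\mathbb P)$. For the pairing $\langle h,g\rangle=\mu\,\E hg$, its dual norm is
\[ \|g\|_{*,n}=\max\big(\|g\|_{L^2(\mu\mathbb P)},\|g\|_{L^{p'}(\mu\mathbb P)}\big). \]

Let $h$ be a scalar function in the $k$--th tail space. The $X$--valued function $f(x)=h(x\,\cdot)$ lies in the $k$--th tail space too. It satisfies $\|f(x)\|_X=\|h\|_X$ and $\|\Delta f(x)\|_X=\|\Delta h\|_X$ for all $x$. Thus $\Gamma\|h\|_X\leqslant\|\Delta h\|_X$. Applying this to $\Delta^{-1}h$, we get for every scalar $g$
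\[ |\langle h,g\rangle|=|\langle\Delta^{-1}h,\Delta g\rangle|\leqslant\Gamma^{-1}\|h\|_X\|\Delta g\|_{*,n}. \]
The annihilator of the tail space consists of the Walsh polynomials of degree less than $k$. By duality, one of them lies within $\Gamma^{-1}\|\Delta g\|_{*,n}$ of $g$.

Take $g=\psi(B_n)$ with $\psi\in C_c^\infty(\R)$. Averaging over permutations of the coordinates, we may assume that the Walsh polynomial is symmetric. It is then of the form $Q_n(B_n)$ with $\deg Q_n<k$, and
\[ \|\psi(B_n)-Q_n(B_n)\|_{*,n}\leqslant\Gamma^{-1}\|\Delta[\psi(B_n)]\|_{*,n}. \]

Keep $k$ fixed and let $n\to\infty$. The central limit theorem and Khintchine's inequality give $\|\phi(B_n)\|_{*,n}\to\|\phi\|_*$ for every continuous $\phi$ of polynomial growth. By Lemma \ref{L:discrete}, the right side tends to $\Gamma^{-1}\|L\psi\|_*$. The Gram matrix of $1,B_n,\dots,B_n^{k-1}$ converges to its Gaussian counterpart, which is invertible. Hence the coefficients of $Q_n$ stay bounded. Along a subsequence we obtain
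\begin{equation}\label{eq:jackson}
\min_{\deg Q<k}\|\psi-Q\|_*\leqslant\Gamma^{-1}\|L\psi\|_*.
\end{equation}

Now let $\psi(x)=\psi_0(R(x-R))$, where $\psi_0$ is a fixed smooth function supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. On the support of $\psi$ we have $|V|\leqslant4$. Hence $\|\psi\|_*\leqslant C$ and $\|L\psi\|_*\leqslant CR^2$. A minimizer $Q$ in \eqref{eq:jackson} satisfies $\|Q\|_*\leqslant2\|\psi\|_*\leqslant2C$. By Lemma \ref{L:corner}, for large $k$,
\[ \|\psi-Q\|_*\geqslant\|\psi-Q\|_{L^2(\nu)}\geqslant c\,\Big|\int_{-1}^1\big(1-Q(R+\xi/R)\big)\,\dd\xi\Big|\geqslant c. \]
So \eqref{eq:jackson} gives $\Gamma\leqslant C'R^2$, which is the claim.
\end{proof*}

\section{Riesz transforms with values in the quotient}\label{S:riesz}

For $f:\Omega_n\to X$ and independent signs $\sigma_j$, let
\[ \|\nabla f\|_q=\Big(\E_\sigma\Big\|\sum_j\sigma_jD_jf\Big\|_q^q\Big)^{1/q}. \]
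\textsc{Lust-Piquard} \cite{LP} proved that $\|\Delta^{1/2}f\|_q\leqslant C_q\|\nabla f\|_q$ for scalar $f$ and $1<q<\infty$; see also \cite{DIPV} for a recent approach to Riesz transforms on the cube. \textsc{Pisier} \cite{Pis} proved the Gaussian analogue in every UMD space. The problem for Banach spaces on the cube is discussed by \textsc{Ivanisvili} and \textsc{Volberg} \cite{IV}. The spaces $X_p$ show that UMD is not enough there.

\begin{theorem}\label{T:riesz}
Let $2<p<\infty$, $1\leqslant q<\infty$ and $s>1/p$. There is no constant $K$ such that $\|\Delta^sf\|_q\leqslant K\|\nabla f\|_q$ for all $n$ and all $f:\Omega_n\to X_p$. This applies in particular to $s=1/2$.
\end{theorem}

\begin{proof}
It suffices to work in quotients of the spaces $\ell^p_d$. Fix $m<n$. Let $E$ be the $L^p$ space of functions $h(S,y)$, where $S$ is uniform among the $m$--element subsets of $\{1,\dots,n\}$ and $y\in\Omega_n$ carries the measure $2^m\mathbb P$. On $E$, the operators $D_j$, $\Delta$ and the translations $\tau_x$ act in $y$. Let $\hat h(S,A)$ be the Walsh coefficients in $y$, and put
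\[ e(S,y)=\mathbf 1(y_i=1\text{ for all }i\in S)=2^{-m}\sum_{A\subset S}y_A, \]
\[ Y=\Big\{h:\sum_{S\supset A}\hat h(S,A)=0\text{ for every }A\Big\}. \]
The subspace $Y$ is translation invariant. The function $e$ has norm one in $E$ and in $E^*$, and it annihilates $Y$. Let $f(x)$ be the class of $\tau_xe$ in $E/Y$. For every $x$,
\[ \|\Delta^sf(x)\|\geqslant\langle\Delta^se,e\rangle=2^{-m}\sum_{l=0}^m\binom ml\,l^s\geqslant\frac12\Big(\frac m2\Big)^s. \]

To bound the gradient we replace $D_je$ by
\[ v_j(S,y)=\begin{cases}-e(S,y^{(j)})&\text{if }j\in S,\\ (n-m)^{-1}\,[(m-\Delta)e](S,y)&\text{if }j\notin S.\end{cases} \]
We claim that $v_j-D_je\in Y$. Fix $A$ with $|A|=l\leqslant m$. If $j\in A$, both functions have coefficient $2^{-m}$ at every $S\supset A$. If $j\notin A$, the coefficients of $D_je$ vanish, and
\[ 2^m\sum_{S\supset A}\hat v_j(S,A)=-\binom{n-l-1}{m-l-1}+\frac{m-l}{n-m}\binom{n-l-1}{m-l}=0. \]
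This proves the claim.

For fixed $S$, the $m$ functions $e(S,y^{(j)})$, $j\in S$, are indicators of disjoint sets of measure one. Also $(m-\Delta)e(S,\cdot)=\sum_{i\in S}(1-D_i)e(S,\cdot)$ has norm at most $m$. Hence, for every $x$ and $\sigma$,
\[ \Big\|\sum_j\sigma_jD_jf(x)\Big\|\leqslant\Big\|\sum_j\sigma_jv_j\Big\|_E\leqslant m^{1/p}+\frac m{n-m}\Big(\Big|\sum_{j=1}^n\sigma_j\Big|+m\Big). \]
By Khintchine's inequality, the last term tends to zero in $L^q(\sigma)$ as $n\to\infty$. A constant $K$ as in the statement would thus satisfy $\frac12(m/2)^s\leqslant Km^{1/p}$ for every $m$, which is impossible.
\end{proof}

\end{document}
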